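\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\calP}{\mathcal P}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On well-posedness of the 3D Euler equations\\ in domains with reentrant edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
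We study the three-dimensional incompressible Euler equations in bounded domains with curved edges of interior angle larger than $\pi$, including the rims of thin screens. The velocity is typically unbounded at such an edge. Assuming that the coefficient of its leading singularity has no zeros initially, we find a necessary and sufficient condition on the initial vorticity for a local strong solution to exist, and we show that the solution is unique. No symmetry or smallness is assumed. For vorticity smooth up to the boundary, the condition is tangency to the edge. We also show that vorticity which initially vanishes near the edge can become unbounded there while the solution persists.
\end{abstract}

\section{Introduction}

\subsection{Ideal flow past sharp edges}

We consider the initial value problem for the incompressible Euler equations
\begin{equation}\label{eq:Euler}\tag{Euler}
\left\{
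\begin{aligned}
&\rd_t u+u\cdot\nb u+\nb p=0,\qquad \dv u=0 &&\text{in }\Omega,\\
&u\cdot n=0 &&\text{on }\rd\Omega,
\end{aligned}
\right.
\end{equation}
in a bounded domain $\Omega\subset\bbR^3$ whose boundary has edges of interior angle larger than $\pi$. Examples are a smooth container with a finite cylinder, a lens, or an infinitely thin plate held fixed inside it. We write $\omega=\curl u$.

When $\rd\Omega$ is smooth, local well-posedness is classical \cite{EM,BB,Temam}. Most of what is known for singular boundaries concerns planar flows.
\begin{itemize}
\item Existence in two dimensions: Global weak solutions were constructed outside a curve by Lacave \cite{La1}, and in very general planar domains by G\'erard-Varet and Lacave \cite{GL}. These proofs rest on the $L^p$ bounds for the transported vorticity, which have no analogue in three dimensions.
\item Uniqueness and regularity in two dimensions: Solutions with bounded vorticity are unique when no angle exceeds $\pi/2$ \cite{BDT,LMW,DT}. For larger angles, the results of \cite{La2,LZ,HZ} require the vorticity to be constant near the singular part of the boundary, and at reentrant corners they also impose a sign. Agrawal and Nahmod \cite{AN} treated sectors of angle in $(\pi/2,\pi)$ for nonnegative vorticity supported on one side of the bisector. Sharp H\"older thresholds in acute sectors and sharp Sobolev thresholds in convex sectors were recently found by Choi \cite{Choi} and Guo \cite{Guo}.
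\item Three dimensions: Elgindi and Jeong \cite{EJ1,EJ2} proved local well-posedness and blow-up in certain symmetric domains with convex edges, where the velocity is Lipschitz. Steady flows in domains with right-angled edges were constructed in \cite{Seth}. Flow around a thin surface was studied in \cite{La3} for the Navier--Stokes equations.
\end{itemize}

We know of no existence and uniqueness theorem for three-dimensional flows that carry vorticity to a reentrant edge. At distance $r$ from an edge of angle $\Theta>\pi$, the velocity has size $r^{\pi/\Theta-1}$ even if the vorticity is smooth. Boundary particles reach the edge in finite time, and the time integral of $|\nb u|$ along their paths diverges. The vortex stretching term therefore cannot be controlled in the usual way. We show that the divergent part of the stretching is undone as a particle leaves the edge, and that it disappears in a suitable moving frame.

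\subsection{Main Results}

Let $E\subset\rd\Omega$ be a nonempty finite union of disjoint smooth simple closed curves, each with an orientation. Near $E$ we use coordinates $(r,\phi,z)$. Here $r$ is the distance from $x$ to the nearest point $\bar x\in E$, $z$ is the arclength parameter of $\bar x$, and $\phi$ is the positively oriented polar angle in the normal plane, measured locally from a parallel normal frame. We assume that $\rd\Omega\setminus E$ is a smooth embedded surface, with $\Omega$ on one or both sides, and that for some small $r_0>0$,
\begin{equation*}
\Omega\cap\{r<r_0\}=\{0<r<r_0,\ f_0(r,z)<\phi<f_1(r,z)\},
\end{equation*}
with $f_0,f_1$ smooth for $0\le r\le r_0$. On each component of $E$ we require either $\pi<f_1-f_0<2\pi$ or $f_1-f_0\equiv2\pi$. In the second case the component is the \emph{rim} of a screen. Distances $|x-x'|$ are measured inside $\Omega$, and $\overline\Omega$ is the completion for this distance, so the two sides of a screen are different parts of the boundary.

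For $r<r_0$ we set
\begin{equation*}
\nu(z)=\frac{\pi}{f_1(0,z)-f_0(0,z)}\in[\tfrac12,1),\qquad
\vartheta=\pi\frac{\phi-f_0}{f_1-f_0},\qquad
S+i\psi=r^{\nu}e^{i\vartheta},\qquad m=r^{\nu-1}.
\end{equation*}
For a straight wedge, $S$ and $\psi$ are the potential and the stream function of the irrotational flow around the edge, and $\nu m$ is its speed. In the rest of $\Omega$ we put $r=r_0$ and $m=1$.

Let $\delta_*$ be the smallest of $\frac14$, the minimum of $1-\nu$ on $E$, and the minimum of $2\nu-1$ on the components of $E$ that are not rims. Exponents $(\delta,\gamma)$ will always satisfy $0<\delta<\delta_*$ and $0<\gamma\le\delta/4$. Fix a small $\kappa=\kappa(\Omega)>0$, let $B_x=\{x'\in\Omega:|x-x'|<\kappa r(x)\}$, and define
\begin{equation*}
\nrm{f}_x=\sup_{B_x}|f|+r(x)^\gamma[f]_{C^\gamma(B_x)},\qquad
\nrm{f}_Y=\sup_{x\in\Omega}r(x)^{1-\delta}\nrm{f}_x,\qquad
\nrm{u}_X=\nrm{u}_{L^2}+\nrm{\curl u}_Y .
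\end{equation*}
Let $L^2_\sigma$ be the $L^2$ closure of the divergence-free fields in $C_c^\infty(\Omega)$, and let $\bbP$ be the orthogonal projection onto it. In any domain, the orthogonal complement of $L^2_\sigma$ consists of the square integrable gradients \cite[Section III.1]{Galdi}. We set $Y=\{f:\nrm f_Y<\infty\}\subset L^2$ and $X=\{u\in L^2_\sigma:\nrm u_X<\infty\}$. Both spaces grow when the exponents decrease.

A \emph{strong solution} on $[0,T]$ is a distributional solution $u\in C([0,T];L^2_\sigma)$ of \eqref{eq:Euler} such that, for some exponents,
\begin{equation*}
\sup_{0\le t\le T}\big(\nrm{\omega(t)}_Y+\nrm{(u\times\omega)(t)}_Y\big)<\infty .
\end{equation*}
Lemma \ref{lem:key} shows that every $u\in X$ has an expansion
\begin{equation*}
u(x)=c[u](\bar x)\,\nb S(x)+O(1)
\end{equation*}
with a continuous function $c[u]$ on $E$, the \emph{edge coefficient}. In particular, any solution in $C([0,T];L^2_\sigma)$ with $\omega\in L^\infty([0,T];C^\gamma(\overline\Omega))$ is a strong solution.

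Let $Z_0,Z_1,Z_2$ be the coordinate vector fields of the coordinates $(S,\psi,z)$, in this order. If $c[u]$ has no zeros, then $(u,Z_1,Z_2)$ is a basis at all points close to $E$, and we can write
\begin{equation}\label{eq:compat}
\curl u=a\,u+\eta_1Z_1+\eta_2Z_2 .
\end{equation}
We call such a field $u\in X$ \emph{compatible} if $a,\eta_1,\eta_2$ are H\"older continuous on $\{r<\rho\}$, up to the edge, for some $\rho>0$. We say that it has \emph{size at most $K$}, where $K\ge2/r_0$, if $\nrm u_X\le K$, $|c[u]|\ge1/K$, and on $\{r<1/K\}$ the frame is a basis and $\nrm{(a,\eta_1,\eta_2)}_{C^\gamma}\le K$. A compatible field has finite size for suitable exponents.

Our first result is that \eqref{eq:Euler} is locally well-posed for compatible data.

\begin{maintheorem}\label{thm:lwp}
Let $u_0\in X$ be compatible, with $c[u_0]$ nowhere zero. Then there are $T>0$ and a unique strong solution on $[0,T]$ with $u(0)=u_0$. For each $t\in[0,T]$, the function $c[u(t)]$ has no zeros and $u(t)$ is compatible. For fixed exponents and data of size at most $K$, the time $T$ is uniform and the solution map is continuous from $L^2$ to $C([0,T];L^2)$.

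Let $T^*$ be the maximal time of existence of a strong solution with nowhere vanishing edge coefficient. If $T^*<\infty$, then for all exponents,
\begin{equation}\label{eq:blowup}
\limsup_{t\to T^*}\Big(\nrm{\omega(t)}_Y+\nrm{(u\times\omega)(t)}_Y+\nrm{1/c[u(t)]}_{L^\infty(E)}\Big)=\infty .
\end{equation}
\end{maintheorem}

The next result shows that compatibility cannot be dropped, and identifies it for regular vorticity.

\begin{maintheorem}\label{thm:nonexist}
Let $u_0\in X$, with $c[u_0]$ nowhere zero.
\begin{itemize}
\item[(i)] If there is a strong solution with initial velocity $u_0$ on some interval $[0,T]$, $T>0$, then $u_0$ is compatible.
\item[(ii)] If $\omega_0=\curl u_0$ is Lipschitz on $\overline\Omega$, then $u_0$ is compatible if and only if $\omega_0$ is tangent to $E$ at every point of $E$.
\end{itemize}
In particular, if $\omega_0$ is smooth up to the boundary and fails to be tangent to $E$ at one point, there is no strong solution on any time interval.
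\end{maintheorem}

The term $au$ in \eqref{eq:compat} allows the vorticity to be unbounded. A well-posedness class has to allow this, even for the best data.

\begin{maintheorem}\label{thm:unbounded}
For every $\Omega$ as above there is a compatible $u_0$, whose vorticity is smooth up to the boundary and vanishes near $E$, such that the solution given by Theorem \ref{thm:lwp} satisfies $\sup_{[0,T]\times\Omega}|\omega|=\infty$.
\end{maintheorem}

\begin{remark}[Examples]
Lemma \ref{lem:V} provides, in every $\Omega$, a field $V\in X$ with $c[V]>0$ whose vorticity is smooth and vanishes near $E$. Let $G$ be any smooth field on $\bbR^3$. For large $\lambda$, the edge coefficient of $u_0=\bbP G+\lambda V$ is positive. A strong solution with this initial velocity then exists exactly when $\curl G$ is tangent to $E$ along $E$.
\end{remark}

\begin{remark}[Scope]
The condition $c[u_0]\neq0$ is open in $X$. It says that the fluid turns around each edge in a definite direction. We do not treat coefficients with zeros, convex edges, or vertices. Uniqueness is asserted among strong solutions, which excludes flows that shed a vortex sheet from the edge.
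\end{remark}

The proof uses the frame $(u,Z_1,Z_2)$, whose vectors have lengths comparable to $m$, $1/m$ and $1$. A particle spends a time of order $r/m$ at distance $r$ from $E$, where $|\nb u|$ is of order $m/r$. Each dyadic scale thus contributes a fixed amount to $\int|\nb u|\,\ud t$. In the frame, the stretching matrix is only $O(mr^{-1+\delta})$, and the contributions are summable. The first frame vector has to be $u$ itself and not its leading part $c\nb S$, because the error in transporting $u$ is exactly $\rd_tu=\bbP(u\times\omega)$, and the singular part $au$ of the vorticity drops out of $u\times\omega$.

Some ingredients come from earlier work. The one-way motion past a planar corner with nonzero corner coefficient is central in \cite{AN}. For the generalized SQG equations in a half-plane, where the velocity is not Lipschitz at the wall, Jeong, Kim and Yao \cite{JKY} and Zlato\v{s} \cite{Zlatos} closed the estimates by giving different weights to different directions, as our frame does. As in \cite{JKY}, we construct the flow by showing that a normal coordinate, here $\psi$, changes by a bounded factor. The iteration \eqref{eq:T} is used for planar wedges in \cite{Guo}, and our $L^2$ estimate for it rests on the classical formula for isovortical variations \cite{AK}.

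\subsection{Outline of the paper}

Section \ref{sec:vel} states the elliptic estimates and computes the stretching matrix in the moving frame. Theorem \ref{thm:lwp} is proved in Section \ref{sec:lwp}, and Theorems \ref{thm:nonexist} and \ref{thm:unbounded} in Section \ref{sec:sharp}. Section \ref{sec:elliptic} contains the proof of the elliptic estimates.

\section{Estimates on the velocity}\label{sec:vel}

Implicit constants may depend on $\Omega$ and on the exponents. We have $1\le m\le r^{-1/2}$ everywhere and $m\ge r^{-\delta}$ where $r<r_0$. On $B_x$, the weights $r$ and $m$ are comparable to their values at $x$, and $\nrm{fg}_x\le\nrm f_x\nrm g_x$. In a bound for $\nrm{\cdot}_x$, the weights are evaluated at $x$.

\subsection{Coordinates near the edge}

Let $(e_r,e_\phi,e_z)$ be the orthonormal frame of the coordinates $(r,\phi,z)$. Since the normal frame is parallel,
\[
\nb=e_r\rd_r+r^{-1}e_\phi\rd_\phi+h^{-1}e_z\rd_z ,
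\]
where $h=1+O(r)$ and $e_z$ are smooth functions of $x$ across $E$. Put $L=|\log r|$. For a weight $W$ that is a product of powers of $r,m,L$, we write $f=\calO(W)$ if
\[
|(r\rd_r)^i\rd_\phi^j\rd_z^kf|\le C_{ijk}WL^k\qquad\text{for all }i,j,k\ge0 .
\]
For vector fields this refers to the Cartesian components. It implies $\nb f=\calO(W/r)$ and $\nrm f_x\lesssim W$.

We have $\vartheta=\nu(\phi-f_0(0,z))+\calO(r)$, and $r^\nu\cos(\nu(\phi-f_0(0,z)))$ is harmonic in each normal plane. Therefore
\begin{equation}\label{eq:gradS}
\begin{gathered}
\nb S=\nu m(\cos\vartheta\,e_r-\sin\vartheta\,e_\phi)+\calO(mrL),\qquad
\nb\psi=\nu m(\sin\vartheta\,e_r+\cos\vartheta\,e_\phi)+\calO(mrL),\\
\nb S\cdot\nb\psi=\calO(m^2rL),\qquad \nb S\cdot\nb z=\calO(mrL),\qquad \Delta S=\calO(m).
\end{gathered}
\end{equation}
We take $r_0$ so small that $|\nb S|\approx|\nb\psi|\approx m$. The two faces that meet at $E$ make up the set $\{\psi=0\}$. Inverting the Jacobian matrix of $(S,\psi,z)$ gives
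\begin{equation}\label{eq:Z}
Z_0,Z_1=\calO(1/m),\qquad Z_2=he_z-(\rd_zS)Z_0-(\rd_z\psi)Z_1=he_z+\calO(rL).
\end{equation}
With $[U,U']=U\cdot\nb U'-U'\cdot\nb U$, we claim that
\begin{equation}\label{eq:comm}
[\nb S,Z_2]=\calO(mL),\qquad [\nb S,Z_1]=\beta\nb S+\calO(L),\qquad\text{where }\beta=\calO\big(1/(mr)\big).
\end{equation}
The first bound follows from $\nb Z_2=\calO(L)$ and $Z_2\cdot\nb=\rd_z+\calO(rL)\cdot\nb$. For the second, write $\nb S=|\nb S|^2Z_0+R$, where $R=\calO(mrL)$ by \eqref{eq:gradS} and \eqref{eq:Z}. Put $\beta=-Z_1\cdot\nb\log|\nb S|^2$. Since $[Z_0,Z_1]=0$,
\[
[\nb S,Z_1]=\beta(\nb S-R)+[R,Z_1],
\]
and both $\beta R$ and $[R,Z_1]$ are $\calO(L)$.

\subsection{Key Lemma}

The following lemma contains all the elliptic information that we need. Much finer edge expansions are known in other function spaces \cite{Dauge,MR}. We give a direct proof of this version in Section \ref{sec:elliptic}.

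\begin{lemma}\label{lem:key}
\begin{itemize}
\item[(i)] For $G\in Y$ we have $\nrm{\bbP G}_Y\lesssim\nrm G_Y$.
\item[(ii)] Let $u\in X$. Then $\nrm u_x+r\nrm{\nb u}_x\lesssim m\nrm u_X$ for all $x\in\Omega$. There is a unique function $c=c[u]$ on $E$ such that, for each $x$ with $r(x)<r_0/2$, the field $v=u-c(\bar x)\nb S$ on $B_x$ satisfies
\begin{equation}\label{eq:key}
|c(\bar x)|+\nrm v_x+r^{1-\delta}\nrm{\nb v}_x\lesssim\nrm u_X .
\end{equation}
The function $c[u]$ is continuous and depends linearly on $u$.
\end{itemize}
\end{lemma}

In \eqref{eq:key} the number $c(\bar x)$ is held fixed on $B_x$, so $c$ is never differentiated. Averaging $u=c(\bar x)\nb S+v$ over a ball $B_x$ with $r(x)=\rho$ gives
\begin{equation}\label{eq:c-interp}
\nrm{c[u]}_{L^\infty(E)}\lesssim\rho^\delta\nrm u_X+\rho^{-3/2}\nrm u_{L^2},\qquad 0<\rho<r_0/2 .
\end{equation}

\begin{remark}\label{rmk:compact}
By the Arzel\`a--Ascoli theorem and dominated convergence, closed balls of $Y$ and of $X$ are compact in $L^2$. On a ball of $Y$, convergence in $L^2$ is equivalent to locally uniform convergence on $\overline\Omega\setminus E$. On a ball of $X$, it implies locally uniform convergence of the gradients as well.
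\end{remark}

\subsection{The stretching matrix in the moving frame}

For $M\ge1$ and $T>0$, let $\calK(M,T)$ be the convex set of all $u\in C^1([0,T];L^2_\sigma)$ such that
\[
\nrm{u(t)}_X+\nrm{\rd_tu(t)}_Y\le M,\qquad c[u(t)]\ge1/M\qquad\text{for }0\le t\le T .
\]
By Remark \ref{rmk:compact}, these fields are $C^1$ on $[0,T]\times(\overline\Omega\setminus E)$. Reversing the orientation of a component of $E$ changes the signs of $S$, $c$ and $Z_2$ there and does not affect compatibility. So we may always assume that an edge coefficient without zeros is positive.

Since $u\cdot\nb u=\frac12\nb|u|^2-u\times\omega$, a strong solution satisfies
\begin{equation}\label{eq:Lamb}
\rd_tu=\bbP(u\times\omega).
\end{equation}
The right-hand side is bounded in $Y$ by Lemma \ref{lem:key} and continuous in $L^2$ by Remark \ref{rmk:compact}. By \eqref{eq:c-interp}, a strong solution with $c[u(0)]>0$ therefore belongs to $\calK(M,T)$ for some $M$ and all small $T$.

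From here to the end of Section \ref{sec:sharp}, implicit constants may also depend on $M$, but not on $T$. Let $\Gamma$ be the matrix with columns $u,Z_1,Z_2$, and where it is invertible set
\begin{equation*}
\Lambda=\Gamma^{-1},\qquad A=-\Lambda\big(\rd_tu,\ [u,Z_1],\ [u,Z_2]\big).
\end{equation*}
If a vector $\xi(t)$ solves $\dot\xi=\xi\cdot\nb u+g$ along a trajectory of $u$, then differentiating $\xi=\Gamma w$ shows that its components $w=\Lambda\xi$ solve
\begin{equation}\label{eq:w}
\dot w=Aw+\Lambda g .
\end{equation}

\begin{lemma}\label{lem:frame}
There is $\rho_0=\rho_0(M)\in(0,\min\{1/M,r_0/8\})$ such that, for $u\in\calK(M,T)$ and $r(x)<\rho_0$,
\begin{gather}
u\cdot\nb S\gtrsim m^2,\qquad |u\cdot\nb\psi|\lesssim\psi/r,\label{eq:oneway}\\
\nrm\Gamma_x+\nrm\Lambda_x\lesssim m,\qquad \nrm A_x\lesssim mr^{-1+\delta}.\label{eq:A}
\end{gather}
Moreover, for all $\xi,\xi'\in\bbR^3$,
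\begin{equation}\label{eq:cross}
|\xi\cdot\nb z|\lesssim|\Lambda\xi|,\qquad |\xi\times\xi'|\lesssim m|\Lambda\xi||\Lambda\xi'| .
\end{equation}
\end{lemma}

\begin{proof}
Write $u=c\nb S+v$ on $B_x$, with $c=c[u(t)](\bar x)$. Then $u\cdot\nb S=c|\nb S|^2+O(m)\gtrsim m^2$ on $B_x$ if $\rho_0$ is small. By \eqref{eq:gradS} and \eqref{eq:key},
\begin{equation}\label{eq:components}
\nrm{u\cdot\nb S}_x\lesssim m^2,\qquad \nrm{u\cdot\nb\psi}_x+r|\nb(u\cdot\nb\psi)|\lesssim m,\qquad \nrm{u\cdot\nb z}_x\lesssim1 .
\end{equation}
The function $u\cdot\nb\psi$ vanishes on the faces. The circular arc from $x$ to the nearer face has length $\lesssim r\sin\vartheta=\psi/m$, and integration along it completes the proof of \eqref{eq:oneway}.

The rows of $\Lambda$ are
\[
\frac{\nb S}{u\cdot\nb S},\qquad \nb\psi-\frac{u\cdot\nb\psi}{u\cdot\nb S}\nb S,\qquad \nb z-\frac{u\cdot\nb z}{u\cdot\nb S}\nb S,
\]
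so \eqref{eq:components} gives $\nrm\Lambda_x\lesssim m$. The bound on $\Gamma$ and \eqref{eq:cross} follow from $\nrm u_x\lesssim m$, $\nrm{Z_j}_x\lesssim1$, $|u\cdot\nb z|\lesssim1$ and $u\times u=0$.

It remains to bound the columns of $A$. For the first, $\nrm{\rd_tu}_x\lesssim r^{-1+\delta}$ suffices. For the third, \eqref{eq:comm} and \eqref{eq:key} give
\[
\nrm{[u,Z_2]}_x\le|c|\,\nrm{[\nb S,Z_2]}_x+\nrm{v\cdot\nb Z_2}_x+\nrm{Z_2\cdot\nb v}_x\lesssim mL+L+r^{-1+\delta}\lesssim r^{-1+\delta}.
\]
For the second, we substitute $c\nb S=u-v$ in \eqref{eq:comm} and obtain
\[
[u,Z_1]=\beta u+R',\qquad R'=-\beta v+[v,Z_1]+\calO(L),\qquad \nrm{R'}_x\lesssim\frac1{mr}.
\]
Since $\Lambda u=(1,0,0)$, we conclude that $\nrm{\Lambda[u,Z_1]}_x\lesssim\frac1{mr}+\frac1r\lesssim mr^{-1+\delta}$.
\end{proof}

\section{Local well-posedness}\label{sec:lwp}

This section proves Theorem \ref{thm:lwp}. Steps 3--5 use Theorem \ref{thm:nonexist}(i), whose proof in Section \ref{sec:sharp} depends only on Step 1.

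\medskip
\noindent\textbf{1. The flow map.} Let $u\in\calK(M,T)$. We call a trajectory of $u$ in $\Omega$ \emph{inner} if it meets $\{r\le\rho_0/2\}$, and \emph{outer} otherwise. On $\{r\ge\rho_0/4\}$ the field $u$ is bounded in $C^1$ by a constant depending on $M$. We can thus choose $T_1=T_1(M)\le1$ so that, for $T\le T_1$, inner trajectories stay in $\{r<\rho_0\}$.

Let $D(x,x')$ be the infimum of $\int r^{-1/2}|\ud x|$ over curves in $\Omega$ from $x$ to $x'$. Then
\begin{equation}\label{eq:D}
D(x',x'')\lesssim r(x)^{-1/2}|x'-x''|\quad(x',x''\in B_x),\qquad D(x,x')\lesssim|x-x'|^{1/2}\quad(x,x'\in\Omega).
\end{equation}
The second bound follows from the first when $x'\in B_x$. Otherwise $r(x),r(x')\lesssim|x-x'|$, and for small $|x-x'|$ we first move both points, at fixed $\vartheta$ and $z$, to a distance comparable to $|x-x'|$ from $E$.

\begin{lemma}\label{lem:flow}
Let $u\in\calK(M,T)$ with $T\le T_1$. The flow of $u$ consists of volume-preserving $C^1$ diffeomorphisms of $\Omega$. For inner trajectories $x(\cdot),\tilde x(\cdot)$ and all $s,t\in[0,T]$, the following hold.
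\begin{itemize}
\item[(a)] We have $\frac{\ud}{\ud t}S(x(t))\gtrsim1$ and $\psi(x(t))\approx\psi(x(s))$, and
\begin{equation}\label{eq:integrable}
\int_0^T(mr^{-1+\varepsilon})(x(\tau))\,\ud\tau\lesssim1/\varepsilon\qquad\text{for }0<\varepsilon\le1 .
\end{equation}
\item[(b)] If $\dot\xi=\xi\cdot\nb u+g$ along $x(\cdot)$ and $w=\Lambda\xi$, then $|w(t)|\lesssim|w(s)|+\int_0^Tm|g|\,\ud\tau$.
\item[(c)] Let $w,\tilde w$ be as in (b), with $g=0$, along $x(\cdot),\tilde x(\cdot)$, and let $D=D(x(t),\tilde x(t))$. Then
\[
|x(s)-\tilde x(s)|\lesssim D^{2/3},\qquad |w(t)-\tilde w(t)|\lesssim|w(s)-\tilde w(s)|+D^\gamma|\tilde w(s)| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider an inner trajectory on its maximal interval of existence in $\Omega$. By \eqref{eq:oneway}, $S$ increases along it and $\ud\tau\lesssim m^{-2}\ud S$. Since $|S|\le r^\nu<1$,
\[
\int mr^{-1+\varepsilon}\,\ud\tau\lesssim\int r^{-\nu+\varepsilon}\,\ud S\le\int_{-1}^1|S|^{-1+\varepsilon}\,\ud S=\frac2\varepsilon .
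\]
Also $|\frac{\ud}{\ud\tau}\log\psi|\lesssim1/r\le mr^{-1+\delta}$, so $\psi$ changes by a bounded factor and the trajectory stays in a compact subset of $\Omega$. An outer trajectory does so too, because $u$ is Lipschitz and tangent to the boundary in $\{r\ge\rho_0/4\}$. Hence all trajectories exist on $[0,T]$. As $u$ is $C^1$ and divergence-free, this proves the first assertion and (a).

By \eqref{eq:A} and \eqref{eq:integrable}, $\int_0^T|A|\,\ud\tau\lesssim1$ along inner trajectories. Gr\"onwall's inequality for \eqref{eq:w} gives (b).

For (c) we may assume that $D$ is small, since otherwise the claims follow from (b). If $\xi$ solves $\dot\xi=\xi\cdot\nb u$ along an inner trajectory $x'(\cdot)$, then (b), \eqref{eq:A}, \eqref{eq:cross} and $m\le r^{-1/2}$ give
\[
r(x'(\tau))^{1/2}|\xi(\tau)|+\mathbf 1_{\{r<r_0\}}|\xi(\tau)\cdot\nb z|\lesssim r(x'(t))^{-1/2}|\xi(t)| .
\]
Along outer trajectories this is immediate. Join $x(t)$ to $\tilde x(t)$ by a curve with $\int r^{-1/2}|\ud x|\le2D$, and transport the curve to time $\tau$. Along its image, $\int r^{1/2}|\ud x|+\int_{\{r<r_0\}}|\ud z|\lesssim D$. In particular $r^{3/2}$ varies by $O(D)$. Fix a large constant $C$ and distinguish two cases.
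\begin{itemize}
\item If $r(x(\tau))^{3/2}\ge CD$, then $r\approx r(x(\tau))$ on the image curve. Its length is $\lesssim Dr^{-1/2}$, and $\tilde x(\tau)\in B_{x(\tau)}$.
\item Otherwise $r\lesssim D^{2/3}$ on the whole image curve, and $z$ varies by $O(D)$ along it.
\end{itemize}
In both cases $|x(\tau)-\tilde x(\tau)|\lesssim D^{2/3}$. We use the H\"older bound in \eqref{eq:A} in the first case. In the second we use the supremum bound together with $1\lesssim Dr^{-3/2}$. Either way,
\[
|A(\tau,x(\tau))-A(\tau,\tilde x(\tau))|\lesssim D^\gamma\Big((mr^{-1+\delta-3\gamma/2})(x(\tau))+(mr^{-1+\delta-3\gamma/2})(\tilde x(\tau))\Big).
\]
Since $\delta-3\gamma/2>\delta/2$, the time integral of the right-hand side is $O(D^\gamma)$ by \eqref{eq:integrable}. Subtracting the equations for $w$ and $\tilde w$ and applying Gr\"onwall's inequality proves (c).
\end{proof}

We also need an identity. Let $u_0\in C^1(\Omega)$ and $\omega_0=\curl u_0$. Let $\Phi_\mu$ be volume-preserving, orientation-preserving diffeomorphisms of $\Omega$ that are jointly $C^1$ in $x$ and a real parameter $\mu$. Put
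\[
\Psi_\mu=\Phi_\mu^{-1},\qquad \alpha_\mu=(\mathrm D\Psi_\mu)^{\top}(u_0\circ\Psi_\mu),\qquad \omega_\mu=(\omega_0\cdot\nb\Phi_\mu)\circ\Psi_\mu,\qquad \xi_\mu=(\rd_\mu\Phi_\mu)\circ\Psi_\mu .
\]
Pullback by the $C^1$ map $(\mu,x)\mapsto\Psi_\mu(x)$ commutes with the exterior derivative in the sense of distributions, as one sees by mollifying the map. For the $1$-form $u_0\cdot\ud x$ this reads
\[
\curl\alpha_\mu=\omega_\mu,\qquad \rd_\mu\alpha_\mu+\nb(\alpha_\mu\cdot\xi_\mu)=\xi_\mu\times\omega_\mu .
\]
Consequently, for every divergence-free $\zeta\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:variation}
\frac{\ud}{\ud\mu}\int_\Omega\alpha_\mu\cdot\zeta\,\ud x=\int_\Omega(\xi_\mu\times\omega_\mu)\cdot\zeta\,\ud x .
\end{equation}

From now on $\Phi_t$ is the flow of $u$ from time $0$ to time $t$. If $u\in\calK(M,T)$ is a strong solution, then $\nb p$ is continuous and $\rd_t[(\mathrm D\Phi_t)^\top(u\circ\Phi_t)]=\nb[(\frac12|u|^2-p)\circ\Phi_t]$. So $u(t)-\alpha_t$ is a gradient, and taking the curl gives Cauchy's formula
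\begin{equation}\label{eq:Cauchy}
\curl u(t)=(\omega_0\cdot\nb\Phi_t)\circ\Psi_t .
\end{equation}

\medskip
\noindent\textbf{2. A priori estimates.} Let $u_0$ have size at most $K$ for the exponents $(\delta,2\gamma)$, with $c[u_0]>0$. The norms of $X$ and $Y$ now refer to $(\delta,\gamma)$. For $M\ge2K$ and $T\le T_1(M)$, let $\calK_0$ be the set of $u\in\calK(M,T)$ with $u(0)=u_0$. For $u\in\calK_0$ define
\begin{equation}\label{eq:T}
\omega^u(t)=(\omega_0\cdot\nb\Phi_t)\circ\Psi_t,\qquad \calT u(t)=u_0+\int_0^t\bbP(u\times\omega^u)\,\ud\tau .
\end{equation}
Along each trajectory, $\omega^u$ solves $\dot\xi=\xi\cdot\nb u$. Since $\rho_0<1/K$, the function $\Lambda\omega_0$ is bounded in $C^{2\gamma}(\{r<\rho_0\})$. Parts (b) and (c) of Lemma \ref{lem:flow}, with $s=0$, give
\[
|\Lambda\omega^u(t,x)|\lesssim1,\qquad |\Lambda\omega^u(t,x)-\Lambda\omega^u(t,x')|\lesssim D(x,x')^{4\gamma/3}+D(x,x')^\gamma\lesssim D(x,x')^\gamma
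\]
on $\{r\le\rho_0/2\}$. By \eqref{eq:D}, $\nrm{\Lambda\omega^u}_x\lesssim1$ when $r(x)\le\rho_0/4$. The component of $\omega^u$ along $u$ does not contribute to $u\times\omega^u$. Hence
\begin{equation}\label{eq:near}
r^{1-\delta}\big(\nrm{\omega^u}_x+\nrm{u\times\omega^u}_x\big)\lesssim r^{1-\delta}m\le r^{1/4}\qquad\text{for }r(x)\le\rho_0/4 .
\end{equation}

Now fix $\rho<\rho_0/4$ and let $r(x)\ge\rho$. If $T$ is small in terms of $M$ and $\rho$, the trajectories through $B_x$ stay in $\{r\ge\rho/2\}$, where $u(t)$ is bounded in $C^{1,\gamma}$. The usual estimates for the flow of such a field, and the bound on $\rd_tu$, give
\[
\nrm{\Psi_t-\mathrm{id}}_{C^1(B_x)}+\nrm{\mathrm D\Phi_t\circ\Psi_t-I}_{C^\gamma(B_x)}+\nrm{u(t)-u_0}_{C^\gamma(B_x)}\lesssim_\rho t .
\]
The difference $\omega_0\circ\Psi_t-\omega_0$ is $O_\rho(t^{2\gamma})$ in $L^\infty(B_x)$ and $O_\rho(1)$ in $C^{2\gamma}(B_x)$, so it is $O_\rho(t^\gamma)$ in $C^\gamma(B_x)$. Using \eqref{eq:near} where $r(x)<\rho$, we obtain
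\begin{equation}\label{eq:close}
\nrm{\omega^u(t)-\omega_0}_Y+\nrm{(u\times\omega^u)(t)-u_0\times\omega_0}_Y\le C_M\rho^{1/4}+C_{M,\rho}T^\gamma\le1,
\end{equation}
if we choose first $\rho$ and then $T$ small in terms of $M$.

By dominated convergence, $u\times\omega^u$ is continuous in time with values in $L^2$. So $\calT u\in C^1([0,T];L^2_\sigma)$. By \eqref{eq:variation} with $\mu=t$,
\begin{equation}\label{eq:Weber}
\int_\Omega\calT u(t)\cdot\zeta\,\ud x=\int_\Omega\alpha_t\cdot\zeta\,\ud x\qquad\text{for all divergence-free }\zeta\in C_c^\infty(\Omega).
\end{equation}
Taking $\zeta$ to be a curl shows that $\curl\calT u=\omega^u$. For small $T$, \eqref{eq:close} and Lemma \ref{lem:key}(i) now give
\[
\nrm{\calT u(t)}_X+\nrm{\rd_t\calT u(t)}_Y\le\nrm{u_0}_X+2+C\big(\nrm{u_0\times\omega_0}_Y+1\big),
\]
with $C$ independent of $M$. By \eqref{eq:compat} and Lemma \ref{lem:key}(ii), the right-hand side is at most a constant $M_0(K)\ge2K$. Also $\nrm{\calT u(t)-u_0}_{L^2}\lesssim T$, so \eqref{eq:c-interp} gives $c[\calT u(t)]\ge1/(2K)$ for small $T$. We conclude that $\calT$ maps $\calK_0$ into itself if $M\ge M_0(K)$ and $T$ is small in terms of $M$.

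\medskip
\noindent\textbf{3. Uniqueness.} We claim that, for $T$ as in Step 2 and $u^0,u^1\in\calK_0$,
\begin{equation}\label{eq:contraction}
\nrm{\calT u^1-\calT u^0}_{L^2([0,T]\times\Omega)}\lesssim T^{1/5}\nrm{u^1-u^0}_{L^2([0,T]\times\Omega)} .
\end{equation}
Put $g=u^1-u^0$ and $u^\lambda=u^0+\lambda g\in\calK_0$ for $0\le\lambda\le1$. The flow $\Phi^\lambda_t$ of $u^\lambda$ is jointly $C^1$ in $(\lambda,t,x)$. Along its trajectories, the field $\xi^\lambda=(\rd_\lambda\Phi_t^\lambda)\circ(\Phi_t^\lambda)^{-1}$ solves $\dot\xi=\xi\cdot\nb u^\lambda+g$ with $\xi(0)=0$. Write $\omega^\lambda=\omega^{u^\lambda}$. By \eqref{eq:Weber}, \eqref{eq:variation} with $\mu=\lambda$, and the density of the test fields in $L^2_\sigma$,
\begin{equation}\label{eq:diff}
\nrm{(\calT u^1-\calT u^0)(t)}_{L^2}\le\int_0^1\nrm{(\xi^\lambda\times\omega^\lambda)(t)}_{L^2}\,\ud\lambda .
\end{equation}
Along an inner trajectory of $u^\lambda$, \eqref{eq:cross} and Lemma \ref{lem:flow}(b), both applied in the frame of $u^\lambda$, give
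\[
|\xi^\lambda\times\omega^\lambda|\lesssim m\int_0^Tm|g|\,\ud\tau .
\]
The same bound holds along outer trajectories, where $\nb u^\lambda$ and $\omega^\lambda$ are bounded. By the Cauchy--Schwarz inequality, along every trajectory,
\begin{equation}\label{eq:traj}
\int_0^T|\xi^\lambda\times\omega^\lambda|^2\,\ud\tau\lesssim\Big(\int_0^Tm^2\,\ud\tau\Big)^2\int_0^T|g|^2\,\ud\tau .
\end{equation}
We have $m^2\le1/\rho$ where $r\ge\rho$, and $m^2\le\rho^{1/4}mr^{-3/4}$ where $r<\rho$. With $\rho=T^{4/5}$, \eqref{eq:integrable} gives $\int_0^Tm^2\,\ud\tau\lesssim T^{1/5}$ on inner trajectories. On outer ones this integral is $O(T)$. We integrate \eqref{eq:traj} over the initial position, use that the flow preserves volume, and insert the result in \eqref{eq:diff}. This proves \eqref{eq:contraction}.

Two strong solutions with the same compatible initial velocity belong to a common set $\calK_0$, once we decrease the exponents, increase $K$ and $M$, and shorten $T$. By \eqref{eq:Lamb} and \eqref{eq:Cauchy}, both are fixed points of $\calT$. So they agree for a short time by \eqref{eq:contraction}.

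Next, let $u$ be a strong solution on $[0,T]$ whose edge coefficient never vanishes. Then $u(t)$ is compatible for every $t\in[0,T]$, by Theorem \ref{thm:nonexist}(i) applied to $u(t+\cdot)$ or to $-u(t-\cdot)$. The short-time argument can thus be restarted at any time. It follows that every strong solution with the same initial velocity coincides with $u$ on their common interval.

\medskip
\noindent\textbf{4. Existence.} Take $M=M_0(K)$, and $T$ so small that Step 2 applies and the factor in \eqref{eq:contraction} is at most $1/2$. Let $u^{(0)}\equiv u_0$ and $u^{(n+1)}=\calT u^{(n)}$. This sequence lies in $\calK_0$ and converges in $L^2([0,T]\times\Omega)$. It is uniformly Lipschitz in time with values in $L^2$, so it converges in $C([0,T];L^2_\sigma)$ to a field $u$, which is bounded in $X$.

By Remark \ref{rmk:compact}, for each $t$ the fields $u^{(n)}\times\omega^{u^{(n)}}=u^{(n)}\times\curl u^{(n+1)}$ converge locally uniformly to $u\times\curl u$. They are bounded in $Y$ by \eqref{eq:close}. So the limit is bounded in $Y$, and we can pass to the limit in \eqref{eq:T}. Thus $u$ satisfies \eqref{eq:Lamb} and is a strong solution. By \eqref{eq:c-interp} we have $c[u(t)]\ge1/M$, so $u\in\calK_0$. By Step 3, $u$ is unique and $u(t)$ is compatible for each $t$.

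The numbers $M$ and $T$ depend only on $\Omega$, $K$ and the exponents. Suppose that data of size at most $K$ converge in $L^2$ to $u_0$. By Remark \ref{rmk:compact} and the Arzel\`a--Ascoli theorem, their solutions form a precompact set in $C([0,T];L^2)$. The limit argument just given shows that each limit point is a strong solution with initial velocity $u_0$, so it equals $u$. This proves continuous dependence.

\medskip
\noindent\textbf{5. Blow-up criterion.} Suppose that $T^*<\infty$ and that \eqref{eq:blowup} fails for some exponents. By \eqref{eq:Lamb}, $u$ is Lipschitz near $T^*$ with values in $L^2$. By Remark \ref{rmk:compact}, it extends to a strong solution on $[0,T^*]$. The coefficient $c[u(T^*)]$ has no zeros by \eqref{eq:c-interp}, and $u(T^*)$ is compatible by Step 3. Step 4 then continues the solution past $T^*$, a contradiction. Theorem \ref{thm:lwp} is proved. \qed

\section{Proof of nonexistence and unbounded vorticity}\label{sec:sharp}

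\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
\underline{Step 1: Necessity of compatibility.} After shortening the time interval, the solution belongs to some $\calK(M,T)$ with $T\le T_1(M)$. By \eqref{eq:Cauchy}, its vorticity solves $\dot\xi=\xi\cdot\nb u$ along trajectories.

Let $r(x)<\rho$, where $\rho<\rho_0/2$ is small in terms of $M$ and $T$. The trajectory from $x$ is inner. By Lemma \ref{lem:flow}(a), there is $c_1=c_1(M)>0$ with
\[
S(\Phi_T(x))\ge c_1T-\rho^{1/2}\ge c_1T/2 .
\]
Since $|S|\le r^{1/2}$, the point $\Phi_T(x)$ lies in $\{(c_1T/2)^2\le r<\rho_0\}$. On this set $\Lambda\omega(T)$ is bounded and $\gamma$-H\"older continuous, by \eqref{eq:A} and $\omega(T)\in Y$. We apply parts (b) and (c) of Lemma \ref{lem:flow} with $t=0$ and $s=T$. For $x,x'\in\{r<\rho\}$ they give, with constants that now depend on $T$,
\[
|\Lambda\omega_0(x)|\lesssim1,\qquad |\Lambda\omega_0(x)-\Lambda\omega_0(x')|\lesssim D(x,x')^{2\gamma/3}\lesssim|x-x'|^{\gamma/3}.
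\]
This proves (i).

\medskip
\noindent\underline{Step 2: Lipschitz vorticity.} We use Lemma \ref{lem:frame} for the time-independent field $u_0$. Suppose first that $\omega_0$ is tangent to $E$ along $E$. The function $b=\omega_0\cdot\nb z$ is Lipschitz, and $\omega_0-bhe_z$ is Lipschitz and vanishes on $E$. By \eqref{eq:Z}, $\nrm{\omega_0-bZ_2}_x\lesssim rL$. Therefore
\[
\Lambda\omega_0=(0,0,b)+f,\qquad \nrm f_x\lesssim mrL\lesssim r^{1/4}.
\]
Such an $f$ is $\gamma$-H\"older continuous up to $E$. Indeed, this is immediate for pairs $x,x'$ with $x'\in B_x$, and for other pairs $r(x),r(x')\lesssim|x-x'|$. So $u_0$ is compatible.

Conversely, let $u_0$ be compatible. The formula for the second row of $\Lambda$ and \eqref{eq:components} give $\eta_1=\omega_0\cdot\nb\psi+O(1)$, so $\omega_0\cdot\nb\psi$ is bounded. Divide by $m$ and let $r\to0$ at fixed $\phi$ and $z$. By \eqref{eq:gradS},
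\[
\omega_0(\bar x)\cdot(\sin\vartheta\,e_r+\cos\vartheta\,e_\phi)=0\qquad\text{for }f_0(0,z)<\phi<f_1(0,z).
\]
The unit vector in parentheses lies in the normal plane and has polar angle $\phi+\frac\pi2-\vartheta=(1-\nu)\phi+\mathrm{const}$. Since $\nu<1$, these vectors span the normal plane. Hence $\omega_0(\bar x)$ is tangent to $E$.
\end{proof}

For Theorem \ref{thm:unbounded} we need a background flow that turns around every edge.

\begin{lemma}\label{lem:V}
There is $V\in X$ with $c[V]\ge1/2$ such that $\curl V$ is smooth up to the boundary and vanishes near $E$.
\end{lemma}

\begin{proof}
Let $\chi_\varepsilon=\chi(r/\varepsilon)$, where $\chi$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Put $U=\nb(\chi_{r_0/4}\psi)\times\nb z$. The function $\chi_{r_0/4}\psi$ is an $H^1$ limit of functions in $C_c^\infty(\Omega\cap\{r<r_0\})$, so $U\in L^2_\sigma$. By \eqref{eq:gradS}, $U=\nb S+\calO(mrL)$ near $E$. Hence $U\in X$ and $c[U]=1$.

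Let $R_\varepsilon=\chi_\varepsilon(\nb S-U)$. It is supported in $\{r\le2\varepsilon\}$, and $R_\varepsilon=\calO(mrL)$ and $\curl R_\varepsilon=\calO(mL)$ uniformly in $\varepsilon$. So $\nrm{\bbP R_\varepsilon}_X\to0$ as $\varepsilon\to0$. Set $V=U+\bbP R_\varepsilon$. Its curl equals $\curl(U+R_\varepsilon)$, which is smooth and vanishes for $r<\varepsilon$. By \eqref{eq:key}, $c[V]\ge1/2$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
Fix exponents. Choose $K\ge4$ so large that $\nrm V_X\le K/2$, and that $\curl V=0$ and $V\cdot\nb S\gtrsim m^2$ on $\{r<2/K\}$. Let $M$ and $T$ be the constants of Step 4 in Section \ref{sec:lwp} for data of size at most $K$.

Pick a point $x_1$ on the face $\{\vartheta=\pi\}$ with $r(x_1)=\rho$, where $\rho$ will be small in terms of $M$ and $T$ only. Choose $G\in C_c^\infty(\bbR^3\setminus E)$ with $\curl G(x_1)=V(x_1)$, and set $u_0=V+\varepsilon\bbP G$. For small $\varepsilon>0$, the field $u_0$ has size at most $K$, and its vorticity is smooth and vanishes near $E$. Moreover $\omega_0(x_1)=\varepsilon u_0(x_1)+O(\varepsilon^2)$. We fix $\varepsilon$ so small that
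\[
|\Lambda\omega_0(x)-(\varepsilon,0,0)|\le\varepsilon/4\qquad\text{for all }x\in\Omega\text{ close to }x_1 .
\]

At such a point $x$ we have $S(x)<0$ and $|S(x)|+\psi(x)\lesssim\rho^{1/2}$. By Lemma \ref{lem:flow}(a), the trajectory from $x$ reaches $\{S=0\}$ at a time $t_x\lesssim\rho^{1/2}$, which is less than $T$ for small $\rho$. Up to that time, $r\le r^\nu\le|S|+\psi\lesssim\rho^{1/2}$. By \eqref{eq:A} and \eqref{eq:integrable}, $\int_0^{t_x}|A|\,\ud\tau\lesssim\rho^{\delta/4}$. If $\rho$ is small, \eqref{eq:w} shows that the first component $a$ of $\Lambda\omega$ is still at least $\varepsilon/4$ at time $t_x$. So at the point $(t_x,\Phi_{t_x}(x))$,
\[
|\omega|\ge\frac{\omega\cdot\nb S}{|\nb S|}=a\,\frac{u\cdot\nb S}{|\nb S|}\gtrsim\varepsilon m,\qquad r^\nu=\psi\lesssim\psi(x).
\]
As $x\to x_1$ we have $\psi(x)\to0$, and hence $r\to0$ and $m\to\infty$.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:elliptic}

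\begin{proof}
We treat both parts together by a Campanato iteration. In case (i) let $u=\bbP G$ and $N=\nrm G_Y$. In case (ii) let $N=\nrm u_X$. In both cases $u\in L^2_\sigma$ and $\nrm u_{L^2}\lesssim N$. Fix $\bar x\in E$. All constants below are independent of $\bar x$.

\medskip
\noindent\underline{Step 1: Straightening the edge.} Normalize $z(\bar x)=0$ and write $\nu_0=\nu(0)$. The coordinates
\[
y=(r\cos\phi',r\sin\phi',z),\qquad \phi'=\vartheta/\nu_0,
\]
identify $\Omega$ near $\bar x$ with the wedge $\{0<\phi'<\pi/\nu_0\}$ near the origin. Let $W_\rho$ be the part of the wedge where $|y|<\rho$, and write $x=\Xi(y)$. We have $\rd_{\phi'}\phi=1+O(|y|)$ and $\rd_r\phi,\rd_z\phi=O(1)$. So, after a rigid motion, $\mathrm D\Xi=I+O(|y|)$. Write
\[
U=(\mathrm D\Xi)^\top(u\circ\Xi),\qquad \avg f_\rho=\Big(\frac1{|W_\rho|}\int_{W_\rho}|f|^2\,\ud y\Big)^{1/2}.
\]
Let $H_\rho$ be the space of functions in $H^1(W_\rho)$ that vanish on $\{|y|=\rho\}$. Since $u$ is orthogonal to all square integrable gradients,
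\begin{equation}\label{eq:weakdiv}
\int_{W_\rho}QU\cdot\nb\zeta\,\ud y=0\quad\text{for }\zeta\in H_\rho,\qquad Q=\det\mathrm D\Xi\,\big((\mathrm D\Xi)^\top\mathrm D\Xi\big)^{-1}=I+O(|y|).
\end{equation}

For each small $\rho$ we can write $U=F+\nb q$ on $W_\rho$, with $q\in H^1(W_\rho)$ and
\begin{equation}\label{eq:F}
\avg F_\rho\lesssim N\rho^{-1+\delta}\quad\text{in case (i)},\qquad \avg F_\rho\lesssim N\rho^\delta\quad\text{in case (ii)}.
\end{equation}
To see this, recall two facts about a half-ball of radius $\rho$ \cite[Chapter I, \S\S2--3]{GR}. Every curl-free $L^2$ field is the gradient of an $H^1$ function. Every divergence-free $L^2$ field $f$ equals $\curl F$ for some $F$ with $\nrm F_{L^2}\le C\rho\nrm f_{L^2}$. Both facts carry over to $W_\rho$ by pulling back differential forms under the dilation $\phi'\mapsto\nu_0\phi'$, whose differential is bounded with bounded inverse. In case (i), let $F$ be the pullback of $G$. In case (ii), $|\curl U|\lesssim Nr^{-1+\delta}$, and we apply the second fact to $f=\curl U$. Since $\avg{r^{-1+\delta}}_\rho\lesssim\rho^{-1+\delta}$, we obtain \eqref{eq:F}.

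\medskip
\noindent\underline{Step 2: Comparison with a harmonic function.} Let $\tilde q$ minimize the Dirichlet integral on $q+H_\rho$, and put $\zeta=q-\tilde q$. By \eqref{eq:weakdiv},
\[
\int_{W_\rho}|\nb\zeta|^2=\int_{W_\rho}\nb q\cdot\nb\zeta=\int_{W_\rho}\big((I-Q)U-F\big)\cdot\nb\zeta .
\]
Hence
\begin{equation}\label{eq:compare}
\avg{U-\nb\tilde q}_\rho\lesssim\avg F_\rho+\rho\avg U_\rho .
\end{equation}
The function $\tilde q$ is harmonic and satisfies the Neumann condition on the two faces. Expand its trace on $\{|y|=\rho\}$ in the Neumann eigenfunctions of the spherical lune. By separation of variables these are
\[
(\sin\theta)^{j\nu_0}\,C_k^{(j\nu_0+1/2)}(\cos\theta)\cos(j\nu_0\phi'),\qquad j,k=0,1,2,\dots,
\]
where $\theta$ is the angle to the edge and $C_k^{(\cdot)}$ is a Gegenbauer polynomial. This writes $\tilde q$ as an $H^1$-convergent sum of homogeneous harmonic functions of degrees $j\nu_0+k$. Their gradients are mutually orthogonal in $L^2(W_s)$ for every $s$.

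The nonconstant terms of degree at most $1$ are multiples of $S_0=r^{\nu_0}\cos(\nu_0\phi')$, of $y_3$, and, when $\nu_0=1/2$, of $y_1$. Let $\calP$ be the span of their gradients. It consists of the fields $c\nb S_0+b$, where $c\in\bbR$ and $b$ is a constant vector tangent to both faces. All other nonconstant terms have degree at least $2\nu_0$ if $\nu_0>1/2$, and at least $3/2$ if $\nu_0=1/2$. So their degree is at least $1+\delta_*$. With $\mathcal E_\rho(f)=\min_{P\in\calP}\avg{f-P}_\rho$, orthogonality and homogeneity give
\begin{equation}\label{eq:decay}
\avg{\nb\tilde q}_{\rho/2}\le2^{1-\nu_0}\avg{\nb\tilde q}_\rho,\qquad \mathcal E_{\rho/2}(\nb\tilde q)\le2^{-\delta_*}\mathcal E_\rho(\nb\tilde q).
\end{equation}

\medskip
\noindent\underline{Step 3: Iteration.} In both cases, \eqref{eq:F}, \eqref{eq:compare} and \eqref{eq:decay} imply
\[
\avg U_{\rho/2}\le(2^{1/2}+C\rho)\avg U_\rho+CN\rho^{-1+\delta}.
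\]
Fix a small $\rho_1$ with $2^{1/2}+C\rho_1\le2^{3/4}$. Since $2^{3/4}<2^{1-\delta}$ and $\avg U_{\rho_1}\lesssim N$, iteration gives
\begin{equation}\label{eq:Morrey}
\avg U_\rho\lesssim N\rho^{-1+\delta},\qquad 0<\rho\le\rho_1 .
\end{equation}
In case (ii), the right-hand side of \eqref{eq:compare} is therefore $O(N\rho^\delta)$, and \eqref{eq:decay} gives
\[
\mathcal E_{\rho/2}(U)\le2^{-\delta_*}\mathcal E_\rho(U)+CN\rho^\delta .
\]
As $\delta<\delta_*$, it follows that $\mathcal E_\rho(U)\lesssim N\rho^\delta$. Let $c_k\nb S_0+b_k$ be the minimizer at radius $s_k=2^{-k}\rho_1$. The two summands are orthogonal, so
\[
|c_0|+|b_0|\lesssim N,\qquad |c_{k+1}-c_k|\,s_k^{\nu_0-1}+|b_{k+1}-b_k|\lesssim Ns_k^\delta .
\]
Thus $c_k\to c$ and $b_k\to b$, where
\begin{equation}\label{eq:Campanato}
|c|+|b|\lesssim N,\qquad \avg{U-c\nb S_0-b}_\rho\lesssim N\rho^\delta\quad\text{for }0<\rho\le\rho_1 .
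\end{equation}
We define $c[u](\bar x)=c$.

\medskip
\noindent\underline{Step 4: Pointwise bounds.} Let $2B_x$ be the ball in $\Omega$ with center $x$ and radius $2\kappa r(x)$. For small $\kappa$, its dilation by $1/r(x)$ is a ball, possibly cut by one smooth piece of boundary, with bounds independent of $x$. Denote the dilated balls by $B\subset2B$ and the piece of boundary by $\Sigma$. We use two classical local Schauder estimates for $f\in L^2(2B)$, each of which includes the assertion that the left-hand side is finite. If $\dv f=0$, $f\cdot n=0$ on $\Sigma$, and $f-G$ is a gradient, then
\begin{equation}\label{eq:Schauder1}
\nrm f_{C^\gamma(B)}\lesssim\nrm f_{L^2(2B)}+\nrm G_{C^\gamma(2B)} .
\end{equation}
For general $f$,
\begin{equation}\label{eq:Schauder2}
\nrm f_{C^{1,\gamma}(B)}\lesssim\nrm f_{L^2(2B)}+\nrm{\curl f}_{C^\gamma(2B)}+\nrm{\dv f}_{C^\gamma(2B)}+\nrm{f\cdot n}_{C^{1,\gamma}(\Sigma)} .
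\end{equation}
These are the $C^{1,\gamma}$ and $C^{2,\gamma}$ estimates for the Neumann problem \cite{ADN,Tro}. For the second, one first subtracts a $C^{1,\gamma}$ vector potential of $\curl f$; see \cite{CDK}.

Where $r(x)$ is bounded below, these estimates and $\nrm u_{L^2}\lesssim N$ give all the claimed bounds. So let $r=r(x)$ be small, and let $\bar x$ be the nearest point of $E$. Then $2B_x\subset\Xi(W_{Cr})$, and the two sets have comparable volumes. In case (i), \eqref{eq:Morrey} and \eqref{eq:Schauder1} give $\nrm u_x\lesssim Nr^{-1+\delta}$, which proves (i).

In case (ii), put $f=u-c\nb S-b$. We have $S\circ\Xi=r^{\nu(z)-\nu_0}S_0$, and $|z|\lesssim r$ on $2B_x$. So $|\nb(S\circ\Xi)-\nb S_0|\lesssim mrL\lesssim r^\delta$ there. Also $(\mathrm D\Xi)^\top b=b+O(Nr)$. By \eqref{eq:Campanato}, the root mean square of $f$ on $2B_x$ is $O(Nr^\delta)$. Furthermore,
\[
\curl f=\curl u,\qquad \dv f=-c\Delta S,\qquad f\cdot n=-c\,\nb S\cdot n-b\cdot n .
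\]
On the faces $n=-\nb\psi/|\nb\psi|$, so \eqref{eq:gradS} gives $\nb S\cdot n=\calO(mrL)$ and $\Delta S=\calO(m)$. The normal of each face is smooth up to $E$ and orthogonal to $b$ at $\bar x$, so the rescaled $C^{1,\gamma}$ norm of $b\cdot n$ is $O(Nr)$. After rescaling, which multiplies $\curl f$ and $\dv f$ by $r$, every term on the right of \eqref{eq:Schauder2} is $O(Nr^\delta)$. Thus
\[
\nrm f_x+r\nrm{\nb f}_x\lesssim Nr^\delta .
\]
Since $v=f+b$, this proves \eqref{eq:key}, and the bound on $\nrm u_x+r\nrm{\nb u}_x$ follows.

Because $|\nb S|\to\infty$ at $E$, the bound \eqref{eq:key} determines $c[u]$, which is therefore linear in $u$. Finally, let two points of $E$ be at a small distance $\rho$. They are the nearest points $\bar x,\bar x'$ of some $x$ and $x'\in B_x$ with $r(x)\approx\rho$. Comparing the two expansions of $u(x')$ gives $|c(\bar x)-c(\bar x')|\lesssim N/m(x)\lesssim N\rho^\delta$. So $c[u]$ is continuous.
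\end{proof}

\end{document}
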